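\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fq}{\mathfrak{q}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Random normal matrices: correlations near\\ a smooth hard wall to all orders}
\author{Claude}
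\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a determinantal Coulomb gas which is excluded from a smooth, finitely connected domain whose boundary lies in the bulk. Neither the potential nor the wall is assumed to be symmetric or analytic. We expand the correlation kernel near the wall to all orders as the number $n$ of particles tends to infinity. At distance $1/n$ from the wall we compute all unbounded terms, which are of order $n^2$, $n\log n$, $n$, $\sqrt n$ and $\log n$. The term of order $n$ oscillates according to the Riemann theta function of the Schottky double of the wall.

We also prove universality in the semi-hard regime, describe the long-range correlations by a weighted Szeg\H{o} kernel up to a bounded error, and give an application to hole probabilities.
\end{abstract}

\section{Introduction: hard walls without symmetry}

If a planar Coulomb gas of $n$ particles is forbidden to enter a region $G$ of its bulk, the displaced charge collects in a layer of width $1/n$ along $\partial G$. The density there is of order $n^2$. This \emph{hard edge} layer is joined to the bulk by a \emph{semi-hard} layer of width $1/\sqrt n$, identified in \cite{ACCL}. We work at the determinantal temperature, where the particles are the eigenvalues of a random normal matrix and all correlations are encoded in a kernel $K_n(z,w)$.

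\medskip The most precise results on $K_n$ near a wall are due to Ameur, Charlier and Cronvall \cite{ACC}. They treat the potential $|z|^{2b}-\frac{2\alpha}{n}\log|z|$ and a centred annulus $G$. For two points on the same ray in the hard edge layer, their main theorem states that
\begin{equation}\label{ACCmain}
K_n(z,w)=C_1n^2+C_2\,n\log n+(C_3+\text{oscillations})\,n+C_4\sqrt n+\bigO(n^{2/5}),
\end{equation}
with oscillations given by the Jacobi theta function. Their numerics suggest that the true error is $\bigO(\log n)$, and they raise the problem of finding theta functions in ensembles without rotation invariance. Their proof uses that the orthogonal polynomials are monomials whose norms are incomplete gamma functions.

\medskip The leading term of \eqref{ACCmain} is known to be universal. This was proved by Seo \cite{Seo} for radial potentials, and by Cronvall and Wennman \cite{CW} for real-analytic potentials and walls bounded by an analytic Jordan curve. To our knowledge, no further term was known without rotational symmetry. Precise expansions of partition functions with a wall in the bulk \cite{F,C1,AFLS,N} also rely on this symmetry, while for other shapes the leading term is found in \cite{AR,C2}. More is known at soft edges \cite{HW,AC,AC2,AJ,BHWY} and for weights that do not vary with $n$, see \cite{Hu} and its references.

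\medskip In this paper we remove the symmetry, allow any finite connectivity, and continue \eqref{ACCmain} to all orders. Like \cite{CW}, we avoid orthogonal polynomials. We expand weighted polynomials in Fourier series along $\partial G$, and approximate the polynomial which represents each Fourier coefficient. For most frequencies this is a local problem. The global geometry enters only near one critical frequency, through a Szeg\H{o} projection. The principle of reducing a Bergman kernel to the inverse of a Toeplitz operator on the boundary goes back, for fixed weights, to Boutet de Monvel, see \cite{E}.

\section{Description of the model}

We write $dA=d^2z/\pi$ and $\Delta=\partial\bar\partial$. The weight is $e^{-nQ-q}$, subject to the following condition.
\begin{itemize}
\item[(A1)] $Q:\C\to\R$ is locally H\"older continuous and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. The function $e^{-q}$ is locally integrable and grows at most polynomially at infinity.
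\end{itemize}
Let $\sigma$ be the equilibrium measure of $Q$ in the absence of a wall, and let $S$ be its support. For a suitable constant $c$, the subharmonic function $\check Q(z)=c+\int\log|z-w|^2d\sigma(w)$ satisfies $\check Q\le Q$ on $\C$ and $\check Q=Q$ on $S$, see \cite[Chapter I]{ST}. The assumption on the wall is as follows.
\begin{itemize}
\item[(A2)] $G\subset\C$ is a domain, bounded or not, whose boundary $\Gamma$ consists of disjoint $C^\infty$ Jordan curves $\Gamma_0,\dots,\Gamma_g$ in the interior of $S$. Near $\Gamma$, both $Q$ and $q$ are $C^\infty$ and $\Delta Q>0$.
\end{itemize}
Conditions (A1) and (A2) are in force throughout. We study the point process
\begin{equation}\label{gas}
\frac{1}{n!\,Z_n(G)}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^ne^{-nQ(z_j)-q(z_j)}\,dA(z_j),\qquad z_j\in\C\setminus G.
\end{equation}
Let $\mathcal P_n$ be the space of polynomials of degree less than $n$, with $\|p\|^2=\int_{\C\setminus G}|p|^2e^{-nQ-q}dA$, and let $k_n$ be its reproducing kernel. The correlation kernel of \eqref{gas} is
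\[
K_n(z,w)=k_n(z,w)\,e^{-\frac12(nQ+q)(z)-\frac12(nQ+q)(w)},\qquad z,w\notin G.
\]

Let $\nu$ be the unit normal on $\Gamma$ pointing out of $G$. We orient $\Gamma$ by $i\nu$, denote the arclength derivative by $\partial_\ell$, and define the curvature $\kappa$ by $\partial_\ell\nu=i\kappa\nu$. Let $V$ be harmonic in $G$ with $V=Q$ on $\Gamma$. If $G$ is unbounded, we require $V-\log|z|^2$ to be bounded at infinity. On $\Gamma$, put
\[
\rho=\tfrac12\partial_\nu(Q-V),\qquad \lambda=\kappa+\tfrac12\partial_\nu\log\Delta Q .
\]
The function $\check Q-V$ is bounded and subharmonic in $G$, vanishes on $\Gamma$, and is not identically zero. Hence $\rho>0$ by Hopf's lemma. The measure $\rho\,|dz|/2\pi$ is the balayage of $\sigma|_G$, and we denote its mass on $\Gamma_j$ by $\sigma_j$. Finally, let $v$ be the bounded harmonic function in $G$ with
\[
v=q+\log\rho\quad\text{on }\Gamma.
\]

Our results cover four regimes.
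\begin{enumerate}
\item Theorem \ref{thm:hard} expands $K_n$ to all orders for nearby points in the hard edge layer.
\item Theorem \ref{thm:semi} does the same in the semi-hard layer.
\item Theorem \ref{thm:macro} determines $K_n$ up to $\bigO(1)$ for distant points in the hard edge layer.
\item Theorem \ref{thm:decay} shows that $K_n$ is smaller than any power of $n$ for distant points in the semi-hard layer.
\end{enumerate}

\section{Main results}

For $j=1,\dots,g$, let $\omega_j$ be the bounded harmonic function in $G$ which equals $1$ on $\Gamma_j$ and $0$ on $\Gamma\setminus\Gamma_j$. Define
\[
\tau_{jk}=\frac i2\int_{\Gamma_j}\partial_\nu\omega_k\,|dz|,\qquad
\theta(y)=\sum_{m\in\Z^g}e^{\pi i\,m\cdot\tau m+2\pi i\,m\cdot y},\quad y\in\C^g.
\]
The matrix $-i\tau$ is real and positive definite, and $\theta$ is the Riemann theta function of the Schottky double of $G$. By Poisson summation, $\theta>0$ on $\R^g$. We define $\mu_n\in\R^g$ and a function $\mathcal F_n$ on $\Gamma$ by
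\begin{align}
\mu_{n,j}&=-\frac1{4\pi}\int_{\Gamma_j}\partial_\nu(nV+v)\,|dz|,\nonumber\\
\mathcal F_n&=\frac12\Big(\partial_\nu(q-v)-\kappa+\sum_{j=1}^g(\partial_j\log\theta)(\mu_n)\,\partial_\nu\omega_j\Big).\label{Fn}
\end{align}
The sum is empty if $g=0$. We also need
\[
H(y)=\frac{e^{-y^2}}{\sqrt\pi\erfc y},\qquad
\mathcal I=\int_{\R}\Big\{yH(y)-\mathbf 1_{y>0}\big(y^2+\tfrac12\big)\Big\}dy,
\]
and, for $k\in\Z$, the entire function
\[
\fm_k(T)=\sum_{l\ge0,\ l\ne-k-1}\frac{(-T)^l}{l!\,(l+k+1)}.
\]
Thus $\fm_k(T)=\int_0^1y^ke^{-Ty}dy$ for $k\ge0$, and $\fm_{-1}(T)=\int_0^1(e^{-Ty}-1)\frac{dy}y$.

In Theorems \ref{thm:hard} and \ref{thm:semi}, the quantities $\nu,\rho,\kappa,\lambda,\Delta Q,\Delta q,\mathcal F_n$ are evaluated at $z_0$, and $c_n$ is a unimodular function near $z_0$, defined after \eqref{Ktrans}.

\begin{theorem}\label{thm:hard}\emph{(``microscopic hard edge case'')}
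Let $z_0\in\Gamma$ and
\[
z=z_0+\frac{\nu t_1}{\rho n},\qquad w=z_0+\frac{\nu t_2}{\rho n},
\]
where $t_1,t_2\in\C$ are such that $z,w\notin G$. For every $N$, as $n\to\infty$,
\begin{equation}\label{full}
K_n(z,w)=c_n(z)\overline{c_n(w)}\sum_{l=0}^N\frac{A_l\,n^2+A_l'\,n\log n+A_l''\sqrt n}{n^l}+\bigO(n^{1-N}),
\end{equation}
uniformly for $z_0\in\Gamma$ and bounded $t_1,t_2$. Here $A_0=\rho^2\fm_1(t_1+\bar t_2)$, and $A_l',A_l''$ are independent of $n$. The $A_l$ with $l\ge1$ are bounded and depend on $n$ only through $\mu_n$ modulo $\Z^g$.

If $t_1,t_2\ge0$, then, with $T=t_1+t_2$ and $T_2=t_1^2+t_2^2$,
\begin{equation}\label{five}
|K_n(z,w)|=C_1n^2+C_2\,n\log n+\big(C_3+\rho e^{-T}\mathcal F_n\big)n+C_4\sqrt n+C_5\log n+\bigO(1),
\end{equation}
where
\begin{align*}
C_1&=\rho^2\fm_1(T),\qquad C_2=\frac{\Delta Q}2,\\
C_3&=\Delta Q\Big(\frac12\log\frac{2\pi\rho^2}{\Delta Q}+\fm_{-1}(T)-T_2\fm_1(T)\Big)+\kappa\rho\Big(\frac{T_2}2\fm_2(T)-T\fm_1(T)\Big),\\
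C_4&=-\sqrt{2\Delta Q}\,\Big(\lambda+\frac{2T\Delta Q}{\rho}\Big)\mathcal I,\\
C_5&=\frac{\Delta q}2-\frac{\Delta Q}{2\rho}(\kappa+\lambda)T-\frac{(\Delta Q)^2}{2\rho^2}(T^2+T_2).
\end{align*}
\end{theorem}

\begin{remark}
The setting of \cite{ACC} is $Q=|z|^{2b}$, $q=-2\alpha\log|z|$ and $G=\{r_1<|z|<r_2\}$. On $\Gamma_1=\{|z|=r_1\}$ we have $\rho=\sigma_1/r_1$, $\kappa=-1/r_1$ and $\lambda=-b/r_1$. Moreover $\tau=\pi i/\log(r_2/r_1)$, and $r_1\mathcal F_n$ is the oscillatory quantity of \cite[Theorem 3.1]{ACC}. The constants $C_1,\dots,C_4$ reduce to those found there. (In the logarithm in their $C_3$, the factor $r_1^{2b}$ should read $r_1^b$, in agreement with their formula for $t_1=t_2=0$.) Since $K_n(z,w)>0$ in this case, the error in \eqref{ACCmain} equals
\[
\Big(\frac{b^2(b+1)r_1^{2b-2}}{2\sigma_1}(t_1+t_2)-\frac{b^4r_1^{4b-2}}{\sigma_1^2}(t_1^2+t_1t_2+t_2^2)\Big)\log n+\bigO(1).
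\]
So the suggested bound $\bigO(\log n)$ is true and optimal. For the same weight and $G=\{|z|>r_1\}$, we get $r_1\mathcal F_n=\alpha+\frac12$. This does not oscillate, as expected in \cite{ACC}, but it is not zero in general.
\end{remark}

\begin{theorem}\label{thm:semi}\emph{(``microscopic semi-hard edge case'')}
Let $z_0\in\Gamma$, let $\fs_1,\fs_2$ lie in a compact subset of $\{\re\fs>0\}$, and let
\[
z=z_0+\frac{\nu\fs_1}{\sqrt{2n\Delta Q}},\qquad w=z_0+\frac{\nu\fs_2}{\sqrt{2n\Delta Q}}.
\]
There are coefficients $E_l$, independent of $n$, such that for every $N$
\begin{gather*}
K_n(z,w)=c_n(z)\overline{c_n(w)}\sum_{l<N}E_l\,n^{1-l/2}+\bigO(n^{1-N/2}),\\
E_0=2\Delta Q\,e^{-\frac12(\re\fs_1)^2-\frac12(\re\fs_2)^2}\int_\R H(y)e^{-y(\fs_1+\bar\fs_2)}dy.
\end{gather*}
If $\fs_1,\fs_2>0$ and $\Sigma_k=\fs_1^k+\fs_2^k$, then $|K_n(z,w)|=E_0n+(\re E_1)\sqrt n+\bigO(1)$, where
\begin{multline*}
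\re E_1=\sqrt{2\Delta Q}\int_\R H(y)e^{-y\Sigma_1-\frac12\Sigma_2}\Big\{\kappa\Big(\frac{y\Sigma_2+\Sigma_3}2-\Sigma_1\Big)\\
-\frac\lambda3\Big(\Sigma_3+3y+2y^3-2(1+y^2)H(y)\Big)\Big\}dy.
\end{multline*}
\end{theorem}

\begin{remark}
For non-radial ensembles, the limit $E_0$ is obtained in \cite[Appendix A]{ACC} under the assumption that the scaling limit is translation invariant. Theorem \ref{thm:semi} removes this assumption.
\end{remark}

We next turn to points which are far apart.

\begin{definition}
Let $H^2_n$ be the Hardy space of holomorphic functions $p$ in $G$, with $p=\bigO(z^{n-1})$ at infinity if $G$ is unbounded, and with squared norm $\int_\Gamma|p|^2e^{-nQ-q}\rho^{-1}|dz|$. We denote its reproducing kernel by $S_n$, and put
\[
\mathcal S_n(z,w)=S_n(z,w)\,e^{-\frac12(nQ+q)(z)-\frac12(nQ+q)(w)},\qquad z,w\in\Gamma,\ z\ne w.
\]
\end{definition}

Let $S_G$ be the classical Szeg\H{o} kernel of $G$ with respect to arclength (for functions vanishing at infinity if $G$ is unbounded). Let $\mathcal U$ and $\mathbf u$ be multivalued holomorphic functions with real parts $nV+v$ and $\frac12(\omega_1,\dots,\omega_g)$. As we recall in Appendix \ref{app},
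\begin{equation}\label{Stheta}
S_n(z,w)=e^{\frac12(\mathcal U(z)+\overline{\mathcal U(w)})}\,S_G(z,w)\,
\frac{\theta(\mathbf u(z)+\overline{\mathbf u(w)}-\mu_n)\,\theta(0)}{\theta(\mathbf u(z)+\overline{\mathbf u(w)})\,\theta(\mu_n)}.
\end{equation}

\begin{theorem}\label{thm:macro}\emph{(``macroscopic hard edge case'')}
Fix distinct $z_1,z_2\in\Gamma$ and $t_1,t_2\ge0$. Let
\[
z=z_1+\frac{\nu(z_1)t_1}{\rho(z_1)n},\qquad w=z_2+\frac{\nu(z_2)t_2}{\rho(z_2)n},\qquad\gamma=\frac{\partial_\ell Q}{2\rho}.
\]
As $n\to\infty$,
\[
K_n(z,w)=2\pi n\,\mathcal S_n(z_1,z_2)\,e^{-(1+i\gamma(z_1))t_1-(1-i\gamma(z_2))t_2}+\bigO(1).
\]
\end{theorem}

\begin{theorem}\label{thm:decay}\emph{(``macroscopic semi-hard edge case'')}
Fix $\epsilon>0$. If $z,w\notin G$ are at distance $\asymp n^{-1/2}$ from $\Gamma$ and $|z-w|\ge n^{-1/2+\epsilon}$, then $K_n(z,w)=\bigO(n^{-N})$ for every $N$.
\end{theorem}

\begin{remark}
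For the annulus, \cite{ACC} obtains Theorem \ref{thm:macro} with error $\bigO((\log n)^2)$ on different circles and $\bigO(\sqrt{n\log n})$ on the same circle. For semi-hard points at macroscopic distance, it proves the bound $\bigO(1)$ and conjectures the bound of Theorem \ref{thm:decay}.
\end{remark}

Our last result concerns the hole probability $Z_n(G)/Z_n(\emptyset)$. Define
\begin{multline*}
\Phi_n(G)=-\frac{n^2}2\int_G(V-Q)\,d\sigma-\frac{\sigma(G)}2\,n\log n\\
+n\int_G\Big(1-v+\frac12\log\frac{\Delta Q}{2\pi}\Big)d\sigma+\frac{\mathcal I\sqrt{2n}}\pi\int_\Gamma\sqrt{\Delta Q}\,|dz|.
\end{multline*}

\begin{corollary}\label{cor:hole}
Let $q=0$. Let $(G_t)_{0\le t\le1}$ be a smooth family of bounded walls whose closures lie in an open subset of $S$ where $Q$ is $C^\infty$ and $\Delta Q>0$. Then
\[
\log\frac{Z_n(G_1)}{Z_n(G_0)}=\Phi_n(G_1)-\Phi_n(G_0)+\bigO(1).
\]
\end{corollary}

For the Ginibre ensemble one can take for $G_0$ a centred disc, where the expansion is known \cite{F,C1}. This determines the logarithm of the hole probability, up to $\bigO(1)$, for every smooth Jordan domain compactly contained in the unit disc.

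Walls with corners, and walls whose boundary meets $\partial S$, are excluded by (A2) and are not treated here.

\medskip\textbf{Outline of the paper.} Section \ref{sec:prelim} contains preliminary estimates. In Section \ref{sec:Fk} we derive a single formula for $K_n$ that covers all four regimes. Theorems \ref{thm:macro} and \ref{thm:decay} are deduced in Section \ref{sec:macro}, Theorems \ref{thm:hard} and \ref{thm:semi} in Section \ref{sec:micro}, and Corollary \ref{cor:hole} in Section \ref{sec:hole}.

\section{Weighted polynomials near the wall}\label{sec:prelim}

Throughout the proofs $h=n^{-1/2}$, and $\bigO(n^{-\infty})$ means $\bigO(n^{-m})$ for every $m$.

\subsection{Coordinates}
A smooth function is \emph{flat} if it vanishes to infinite order on $\Gamma$, and \emph{almost holomorphic} if its $\bar\partial$-derivative is flat. By Borel's lemma, smooth functions on $\Gamma$ have almost holomorphic extensions. We fix three almost holomorphic functions near $\Gamma$, each multivalued with constant imaginary periods:
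\begin{itemize}
\item $\zeta=x+is$ extends $i\int\rho\,|dz|$;
\item $\fq$ extends $q+i\int\partial_\nu q\,|dz|$;
\item $\mathcal V$ is holomorphic in $G$ with real part $V$, and is extended smoothly across $\Gamma$. We keep the notation $V=\re\mathcal V$.
\end{itemize}
On $\Gamma$ we have $\partial\zeta=\rho\bar\nu$. Thus, for small $x_0$, the pair $(x,s)$ with $|x|\le2x_0$ and $s\in\R/2\pi\sigma_j\Z$ gives coordinates near $\Gamma_j$, in which $G=\{x<0\}$. Let $\mathcal J=|\partial\zeta|^2-|\bar\partial\zeta|^2$ be the Jacobian. Differentiating $\partial\zeta=\rho\bar\nu$ along $\Gamma$ gives, for $z_0\in\Gamma$ with $\zeta(z_0)=is_0$ and real $d$,
\begin{equation}\label{zeta}
\begin{aligned}
\zeta(z_0+\nu d)&=is_0+\rho d-\tfrac12(\kappa\rho+i\partial_\ell\rho)d^2+\bigO(d^3),\\
\mathcal J(z_0+\nu d)^{1/2}&=\rho(1-\kappa d)+\bigO(d^2).
\end{aligned}
\end{equation}

To a function $p$ we associate its \emph{transform}
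\begin{equation}\label{transform}
F=\frac{p\,e^{-(n\mathcal V+\fq)/2}}{\sqrt\pi\,\partial\zeta},
\end{equation}
regarded as a function of $\zeta$. Then $|p|^2e^{-nQ-q}dA=|F|^2W\,dx\,ds$, where
\[
W=e^{-2nx-\phi},\qquad\phi=nR+r,\qquad R=Q-V-2x,\qquad r=q-\re\fq+\log\frac{\mathcal J}{|\partial\zeta|^2}.
\]
Both $R$ and $r$ are $\bigO(x^2)$. Up to flat terms, $(\partial_x^2+\partial_s^2)R=4\Delta Q/\mathcal J$ and $(\partial_x^2+\partial_s^2)r=4\Delta q/\mathcal J$. By \eqref{zeta}, it follows that $R=Bx^2+R_3x^3+\dots$ and $r=r_2x^2+\dots$, with
\begin{equation}\label{taylor}
B=\frac{2\Delta Q}{\rho^2},\qquad R_3=\frac{2B\lambda}{3\rho},\qquad r_2=\frac{2\Delta q}{\rho^2}.
\end{equation}
We shrink $x_0$ so that, for large $n$ and $0\le x\le x_0$, the function $\phi$ increases with $x$ and $\phi\asymp nx^2$.

Let $\mathbf K(\zeta_1,\zeta_2)$ be the sum of $F(\zeta_1)\overline{F(\zeta_2)}$ over the transforms of an orthonormal basis of $\mathcal P_n$. We write $\zeta_1=x_1+is_1=\zeta(z)$, $\zeta_2=x_2+is_2=\zeta(w)$ and $Z=\zeta_1+\bar\zeta_2$. Then
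\begin{equation}\label{Ktrans}
K_n(z,w)=c_n(z)\overline{c_n(w)}\cdot\tfrac12\sqrt{\mathcal J(z)\mathcal J(w)}\,e^{-\frac12\phi(\zeta_1)-\frac12\phi(\zeta_2)}\cdot2\pi e^{-nZ}\mathbf K(\zeta_1,\zeta_2),
\end{equation}
where $c_n$ is the phase of $\partial\zeta\,e^{n\zeta+(n\mathcal V+\fq)/2}$.

The following bound is essentially the a priori estimate of \cite[Section 2]{CW}.

\begin{lemma}\label{lem:apriori}
If $p\in\mathcal P_n$ and $\|p\|\le1$, then for $0\le x\le x_0$ and every $m\ge0$,
\[
|\partial_s^mF|\le C_mn^{m+1}W^{-1/2},\qquad|\partial_{\bar\zeta}F|\le C_mn^2x^mW^{-1/2}.
\]
\end{lemma}
\begin{proof}
The mean value inequality on discs of radius $c/n$ gives $|p|^2e^{-nQ}\le Cn^2$ for $1/n\le x\le\frac32x_0$. Since $\Delta V$ is flat, the function $\log|p|^2-nV+nx^2\mathbf 1_{x>0}$ is subharmonic in $G\cup\{0\le x<1/n\}$ for large $n$. If $G$ is unbounded, it tends to $-\infty$ at infinity. As $n|Q-V|\le C$ for $|x|\le1/n$, the maximum principle extends the bound $|p|^2e^{-nQ}\le Cn^2$ to $|x|\le1/n$. Cauchy's estimates now give $|p^{(m)}|e^{-nQ/2}\le C_mn^{m+1}$ for $0\le x\le x_0$. The lemma follows by differentiating \eqref{transform}.
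\end{proof}

\subsection{The Szeg\H{o} projection}
When $s$ increases by $2\pi\sigma_j$ near $\Gamma_j$, all transforms are multiplied by the same unimodular constant. Let $L^2_n$ be the space of functions on $\Gamma$ with this quasi-periodicity, with inner product $\langle F_1,F_2\rangle=\int_\Gamma F_1\overline{F_2}\,ds$. The operator $D=-i\partial_s$ has the orthonormal eigenbasis
\[
e_k=(2\pi\sigma_j)^{-1/2}e^{k\zeta}\ \text{ near }\Gamma_j,\qquad e_k=0\ \text{ near }\Gamma\setminus\Gamma_j,\qquad k\in\Lambda_j,
\]
restricted to $\Gamma$. Here $\Lambda_j$ is a translate of $\sigma_j^{-1}\Z$. We write $\Lambda$ for the disjoint union of the $\Lambda_j$.

Let $\mathcal H\subset L_n^2$ consist of the boundary values of transforms of elements of $H^2_n$. Let $\Pi$ be the orthogonal projection onto $\mathcal H$, and $\Pi_+$ the orthogonal projection onto the span of the $e_k$ with $k\ge0$. These objects depend on $n$ only through the multipliers of $e^{n\mathcal V/2}$, that is, through $\mu_n$ modulo $\Z^g$. We call an operator \emph{smoothing} if its kernel is smooth and each derivative is bounded uniformly in $n$.

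\begin{lemma}\label{lem:szego}
The operator $\Pi-\Pi_+$ is smoothing.
\end{lemma}
\begin{proof}
We follow Kerzman and Stein \cite{KS}. Choose an interior point $w_j$ of each bounded component of $\C\setminus G$. There are bounded real exponents $y_j=y_j(n)$, with sum zero if $G$ is unbounded, such that $e^{n\mathcal V/2}\prod(z-w_j)^{-y_j}$ is single-valued. Hence $\mathcal H=f_nH^2(G)$, where $H^2(G)$ is the classical Hardy space and
\[
f_n=e^{-\fq/2}(\partial\zeta)^{-1}\prod(z-w_j)^{-y_j}.
\]
All derivatives of $f_n^{\pm1}$ are bounded uniformly in $n$.

Conjugating the Cauchy projection onto $H^2(G)$ by $f_n$ gives a projection $\mathcal C$ onto $\mathcal H$. The kernels of $\mathcal C$ and $\Pi_+$ are uniformly smooth off the diagonal. Near the diagonal, both equal $\frac i{2\pi}(s_1-s_2+i0)^{-1}$ plus a uniformly smooth function. So $\mathcal C-\Pi_+$ and $X=\mathcal C-\mathcal C^*$ are smoothing. From $\Pi\mathcal C=\mathcal C$ and $\mathcal C\Pi=\Pi$ we get $\Pi=\mathcal C-\Pi X=\mathcal C^*+X\Pi$. Therefore
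\[
\Pi=\mathcal C^*+X\mathcal C-X\Pi X.
\]
The last two terms are smoothing, since $\Pi_+$ commutes with $D$ and $\|\Pi\|\le1$.
\end{proof}

In particular, $\Pi$ is bounded on every Sobolev space, uniformly in $n$.

\subsection{Fourier coefficients and their representers}
Fix $C_0>0$ and an integer $N$. For a constant $M$, put
\[
\xi_0=M\sqrt{n\log n},\qquad\Lambda^*=\{k\in\Lambda:-n\le k\le n+\xi_0\}.
\]

\begin{lemma}\label{lem:laurent}
If $M$ is large enough, then for $p\in\mathcal P_n$ and $0\le x\le C_0h$,
\[
F(\zeta)=\sum_{k\in\Lambda^*}\langle F,e_k\rangle e_k(\zeta)+\bigO\big(n^{-N-1}e^{nx}\|p\|\big).
\]
\end{lemma}
\begin{proof}
Let $\|p\|=1$, and let $f_k(x)$ be the $k$-th Fourier coefficient of $s\mapsto e^{-nx}F(x+is)$. We have $\partial_x=D+2\partial_{\bar\zeta}$, and $e^{\phi}$ is bounded by a power of $n$ for $0\le x\le\xi_0/n$. On this interval, Lemma \ref{lem:apriori} gives
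\[
f_k'+(n-k)f_k=\bigO(n^{-\infty}),\qquad|f_k(x)|\le Cne^{C'nx^2},
\]
uniformly in $k$, where we may take $C'\ge1$.

Let $x\le C_0h$. For $k\le n+\xi_0$ we integrate from $0$ and find $f_k(x)=e^{(k-n)x}f_k(0)+\bigO(n^{-\infty})$. If $k<-n$, then $f_k(0)=\langle F,(\Pi-\Pi_+)e_k\rangle=\bigO(n^{-\infty})$ by Lemma \ref{lem:szego}. For $k>n+\xi_0$ we integrate backwards from $x_*=\xi_0/(4C'n)$, which exceeds $2x$ for large $n$. This gives
\[
|f_k(x)|\le Cne^{-\xi_0x_*/2+C'nx_*^2}+\bigO(n^{-\infty})=\bigO\big(n^{1-M^2/(16C')}\big).
\]
We sum these estimates over $|k|\le n^2$. The remaining terms contribute $\bigO(n^{-\infty})$, because $|f_k(x)|\le C_mn^{m+1}|k|^{-m}$ by Lemma \ref{lem:apriori}.
\end{proof}

Let $p_k\in\mathcal P_n$ be the Riesz representer of the functional $p\mapsto\langle F,e_k\rangle$, and let $F_k$ be its transform. By Lemmas \ref{lem:apriori} and \ref{lem:laurent},
\begin{equation}\label{Ksum}
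\mathbf K(\zeta_1,\zeta_2)=\sum_{k\in\Lambda^*}F_k(\zeta_1)\overline{e_k(\zeta_2)}+\bigO\big(n^{-N}e^{n(x_1+x_2)}\big),\qquad0\le x_1,x_2\le C_0h.
\end{equation}
The next lemma tells us how to recognize $F_k$. It rests on a $\bar\partial$-correction of the kind used in \cite{HW,CW}. We write $\langle F,\Psi\rangle_W=\iint_{0\le x\le x_0}F\overline\Psi W\,dx\,ds$.

\begin{lemma}\label{lem:correct}
Let $P$ be smooth on $\{0\le x\le x_0\}$ and zero near $x=x_0$, and let $\Psi$ be its transform. Suppose that $\Psi|_\Gamma\in\mathcal H$, that $|\bar\partial P|e^{-nQ/2}\le\varepsilon$, and that
\[
|\langle F,\Psi\rangle_W-\langle F,e_k\rangle|\le\varepsilon\|p\|\qquad\text{for all }p\in\mathcal P_n.
\]
Then $|F_k-\Psi|W^{1/2}\le Cn^C\varepsilon$ for $0\le x\le x_0$, where $C$ depends only on $Q,q,G$.
\end{lemma}
\begin{proof}
Extend $P$ to $G$ as the element of $H^2_n$ with the same (smooth) boundary values, and by zero to the rest of $\C$. The extension is continuous, so $\bar\partial P$ has no singular part on $\Gamma$. Put $\psi=(n-1)\check Q$. As $\psi$ is subharmonic, H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives $u$ with $\bar\partial u=\bar\partial P$ and
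\[
\int_\C\frac{|u|^2e^{-\psi}}{(1+|z|^2)^2}\,dA\le\int_\C|\bar\partial P|^2e^{-\psi}dA\le C\varepsilon^2.
\]
The last step uses that $\check Q=Q$ near $\Gamma$. Near infinity $u$ is holomorphic, and convergence of the integral forces $u=\bigO(z^{n-1})$. Thus $P-u\in\mathcal P_n$.

By (A1), outside a large fixed disc we have $e^{-nQ-q}\le Ce^{-\psi}(1+|z|^2)^{-2}$ for large $n$. On compact sets we have $e^{-nQ}\le Ce^{-\psi}$. There we use the Cauchy--Pompeiu estimate
\[
|u(z)|^2\le C\Big(d^{-2}\int_{|w-z|<d}|u|^2dA+d^2\sup_{|w-z|<d}|\bar\partial u|^2\Big).
\]
By H\"older continuity, $d$ can be taken as a negative power of $n$ for which $nQ$ varies by $\bigO(1)$ on the disc. This gives $|u|e^{-nQ/2}\le Cn^C\varepsilon$ on compact sets. Since $e^{-q}$ is locally integrable, $\|u\|\le Cn^C\varepsilon$. The last hypothesis now implies $\|P-u-p_k\|\le Cn^C\varepsilon$, and Lemma \ref{lem:apriori} finishes the proof.
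\end{proof}

\section{Asymptotics of $F_k$}\label{sec:Fk}

Given $N$, we first choose $M$ large, and then a large integer $J$. We write $\varepsilon_n$ for any quantity $n^{C-J/2}$ whose exponent $C$ may depend on $M$ \emph{but not on $J$}. Implied constants may depend on both. Thus errors $\bigO(\varepsilon_n)$ become $\bigO(n^{-N})$ when $J$ is large.

\subsection{The local symbol}
Put $x=hX$, expand in powers of $h$, and integrate term by term to define differential operators $\mathcal A_j(\eta)$ in $s$:
\begin{equation}\label{formal}
\int_0^\infty e^{-2\eta X}\,e^{hXD}\circ e^{-\phi(hX+is)}\circ e^{hXD}\,dX=\sum_{j\ge0}h^j\mathcal A_j(\eta),\qquad\eta\in\R.
\end{equation}
This is an identity of formal series. The coefficient of $h^l$ in $\phi-BX^2$ is a combination of $X^l$ and $X^{l+2}$. Hence $\mathcal A_j$ is a finite sum of terms $c(s)\alpha_{j+2l}D^m$, with $c$ smooth, $l\ge0$, $m\le j$, and
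\[
\alpha_l(s,\eta)=\int_0^\infty X^le^{-2\eta X-B(s)X^2}dX.
\]
In particular,
\begin{equation}\label{A012}
\mathcal A_0=\alpha_0,\qquad\mathcal A_1=2\alpha_1D-(R_3+DB)\alpha_3,\qquad\mathcal A_2=\alpha_2(2D^2-r_2)+\cdots,
\end{equation}
where the omitted terms contain $\alpha_4$ or $\alpha_6$. Define
\begin{equation}\label{rec}
a_0=\frac1{\alpha_0},\qquad a_j=-\frac1{\alpha_0}\sum_{l=1}^j\mathcal A_la_{j-l}.
\end{equation}
Let $\mathfrak S^m$ be the class of smooth functions $b(s,\eta)$, periodic in $s$, with the following two properties.
\begin{itemize}
\item As $\eta\to+\infty$, $b$ has a termwise differentiable expansion in the powers $\eta^m,\eta^{m-2},\dots$.
\item As $\eta\to-\infty$, every derivative of $b$ is bounded by a power of $|\eta|$ times $e^{-\eta^2/\max B}$.
\end{itemize}

\begin{lemma}\label{lem:symbol}
We have $a_j\in\mathfrak S^{1-j}$ for all $j\ge0$.
\end{lemma}
\begin{proof}
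By Watson's lemma, $\alpha_l$ has an expansion at $+\infty$ in $\eta^{-l-1},\eta^{-l-3},\dots$, with leading term $l!(2\eta)^{-l-1}$. At $-\infty$ we have $\alpha_0\asymp e^{\eta^2/B}$ and $\alpha_l/\alpha_0=\bigO(|\eta|^l)$. Derivatives are controlled by $\partial_\eta\alpha_l=-2\alpha_{l+1}$ and $\partial_s\alpha_l=-B'\alpha_{l+2}$. So $a_0\in\mathfrak S^1$, and $\alpha_0^{-1}\mathcal A_l$ maps $\mathfrak S^m$ into $\mathfrak S^{m-l}$.
\end{proof}

We now truncate the series and set
\[
\mathbf A(\xi)=\sum_{j=0}^Jh^{j+1}\mathcal A_j(h\xi),\qquad a(s,\xi)=\sum_{j=0}^Jh^{j-1}a_j(s,h\xi).
\]
For $\xi\ge-\xi_0$ we have $\alpha_0(s,h\xi)\le Cn^{CM^2}$. By \eqref{rec} and Lemma \ref{lem:symbol}, for every $m$,
\begin{equation}\label{inverse}
\|a(\cdot,\xi)\|_{C^m}=\bigO(n),\qquad\mathbf A(\xi)a(\cdot,\xi)=1+\bigO(\varepsilon_n),\qquad-\xi_0\le\xi\le n.
\end{equation}
Because the expansions at $+\infty$ proceed in steps of two, only integer powers of $n$ appear near $\xi=n$. First,
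\begin{equation}\label{Bop}
2n\mathbf A(n)=1+n^{-1}\mathcal B,
\end{equation}
where $\mathcal B$ is a differential operator whose coefficients have expansions in nonnegative powers of $1/n$ in every $C^m$. Second, there are polynomials $\pi_l(s,k)$ in $k$, of degree at most $l$ and with $\pi_0=2$, such that in every $C^m$ and for every $L$,
\begin{equation}\label{anear}
a(s,n-k)=\sum_{l<L}n^{1-l}\pi_l(s,k)+\bigO\big(n^{1-L}(1+k)^L\big),\qquad0\le k\le n+\xi_0.
\end{equation}
For $k\le n/2$ this follows by expanding the powers of $1-k/n$. For $k>n/2$ each term is bounded by the error term.

\subsection{Reduction of the inner product to $\Gamma$}
Let $\mathsf e(y)=\sum_{l=0}^Jy^l/l!$. For a smooth function $b(s)$, put $\tilde b(\zeta)=\mathsf e(xD)b(s)$. Let $\delta=h\log n$, and fix a smooth $\chi$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For real $k$ with $e^{iks}b\in L^2_n$, define
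\[
\mathsf E_kb=\chi(x/\delta)\,e^{k\zeta}\,\tilde b(\zeta).
\]

\begin{lemma}\label{lem:gram}
There is $m=m(J)$ such that the following holds uniformly for $0\le k\le n+\xi_0$. If $P$ is the function with transform $\mathsf E_kb$, then $|\bar\partial P|e^{-nQ/2}=\bigO(\varepsilon_n\|b\|_{C^m})$. Moreover, for $p\in\mathcal P_n$,
\begin{equation}\label{gram}
\langle F,\mathsf E_kb\rangle_W=\langle F,e^{iks}\mathbf A(n-k)b\rangle+\bigO\big(\varepsilon_n\|p\|\,\|b\|_{C^m}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi=n-k$ and $\|p\|=\|b\|_{C^m}=1$. Since $\phi\asymp nx^2$,
\begin{equation}\label{gauss}
e^{2\xi_0x-\phi/2}\le n^{CM^2}\quad(0\le x\le\delta),\qquad e^{2\xi_0x-\phi/2}=\bigO(n^{-\infty})\quad(\tfrac\delta2\le x\le\delta).
\end{equation}
We have $|e^{k\zeta}|W^{1/2}=e^{-\xi x-\phi/2}$ and $2\partial_{\bar\zeta}\tilde b=-x^JD^{J+1}b/J!$. Every term of $\bar\partial P$ thus contains $x^J$, a flat factor, or a derivative of $\chi$. The first claim follows from \eqref{gauss}.

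For the second claim, fix $x\in[0,\delta]$ and put $f_x(s)=\chi(x/\delta)e^{-\phi(x+is)}\tilde b(x+is)$. For $0\le y\le x$, let
\[
Y_x(y)=e^{k(x-y)}\big\langle F(y+i\,\cdot),\,e^{iks}\mathsf e((x-y)D)f_x\big\rangle.
\]
The left side of \eqref{gram} is $\int_0^\delta e^{(k-2n)x}Y_x(x)\,dx$. Using $\partial_yF=DF+2\partial_{\bar\zeta}F$ and the symmetry of $D$, we get
\[
Y_x'(y)=e^{k(x-y)}\Big(\frac{(x-y)^J}{J!}\big\langle F,e^{iks}D^{J+1}f_x\big\rangle+2\big\langle\partial_{\bar\zeta}F,e^{iks}\mathsf e((x-y)D)f_x\big\rangle\Big),
\]
with $F$ evaluated at $y+is$. Now $|D^lf_x|\le C(\log n)^{2l}e^{-\phi(x+is)}$ for $l\le J+1$, and $\phi(y+is)\le\phi(x+is)$. By Lemma \ref{lem:apriori} and \eqref{gauss},
\[
e^{(k-2n)x}|Y_x'(y)|\le Cn^2\delta^J(\log n)^{2J+2}\sup_se^{-\xi(2x-y)-\phi(x+is)/2}=\bigO(\varepsilon_n).
\]
We may therefore replace $Y_x(x)$ by $Y_x(0)$. Since $F=\bigO(n)$ on $\Gamma$, it remains to show that
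\[
\int_0^\delta e^{-2\xi x}\,\mathsf e(xD)f_x\,dx=\mathbf A(\xi)b+\bigO(\varepsilon_n).
\]
Put $x=hX$, so that $X\le\log n$ and $hX^3\to0$. Taylor's formula in $h$ yields the terms of \eqref{formal} with $j\le J$. The remainder in the integrand is at most $h^{J+1}e^{-2h\xi X-BX^2}$ times a power of $\log n$, and its integral is $\bigO(\varepsilon_n)$. Removing $\chi$ from the main terms and integrating to $X=\infty$ costs $\bigO(n^{-\infty})$, because $h\xi\ge-M\sqrt{\log n}$.
\end{proof}

\subsection{The global correction}

\begin{lemma}\label{lem:Fk}
Uniformly for $k\in\Lambda^*$ and $0\le x\le C_0h$,
\begin{equation}\label{Fk}
F_k(\zeta)=\mathbf 1_{k\ge0}\,e_k(\zeta)\,\tilde a(\zeta,n-k)+\tilde b_k(\zeta)+\bigO(\varepsilon_ne^{nx}).
\end{equation}
Here $b_k\in L^2_n$ is smooth, and for all $L$ and $m$,
\begin{equation}\label{bk}
\Big\|b_k-\sum_{l<L}n^{1-l}b_{k,l}\Big\|_{C^m}\le\frac{Cn^{1-L}}{(1+|k|)^m},\qquad\|b_{k,l}\|_{C^m}\le\frac C{(1+|k|)^m}.
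\end{equation}
The $b_{k,l}$ are defined for all $k\in\Lambda$ and depend on $n$ only through $\mu_n$ modulo $\Z^g$. The first one is $b_{k,0}=2(\Pi-\Pi_+)e_k$.
\end{lemma}
\begin{proof}
On $\Gamma$, put
\[
\varphi_k=\mathbf 1_{k\ge0}\,e_k\,a(\cdot,n-k),\qquad\psi_k=(1-\Pi)\varphi_k,\qquad\mathcal T=2n\sum_{l=0}^J(-n^{-1}\Pi\mathcal B)^l\,\Pi.
\]
By \eqref{Bop},
\begin{equation}\label{toep}
\Pi\mathbf A(n)\mathcal T=\Pi-(-n^{-1}\Pi\mathcal B)^{J+1}\Pi.
\end{equation}
Define
\[
b_k=-\psi_k+\mathcal T\big(\mathbf A(n)\psi_k+\mathbf 1_{k<0}\Pi e_k\big).
\]

Let $c$ be smooth and periodic. Its Fourier coefficients decay rapidly, so by Lemma \ref{lem:szego} every $C^m$ norm of $(1-\Pi)(ce_k)$ decays faster than any power of $k$ as $k\to+\infty$. Each such bound involves finitely many derivatives of $c$. The same decay holds for $\Pi e_k$ as $k\to-\infty$. Inserting \eqref{Bop} and \eqref{anear} into the definition of $b_k$ now gives \eqref{bk}. Since $\Pi\psi_k=0$, the term $\mathcal T\mathbf A(n)\psi_k$ does not contribute at order $n$. So $b_{k,0}$ equals $-2(1-\Pi)e_k$ for $k\ge0$ and $2\Pi e_k$ for $k<0$, as claimed.

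For $k\in\Lambda_j$, let $a^{(k)}$ equal $(2\pi\sigma_j)^{-1/2}a(\cdot,n-k)$ on $\Gamma_j$ and zero on the other curves. Put
\[
\Psi=\mathbf 1_{k\ge0}\,\mathsf E_ka^{(k)}+\mathsf E_0b_k.
\]
Its trace $\varphi_k+b_k$ is the sum of $\Pi\varphi_k$ and an element of the range of $\mathcal T$, so it belongs to $\mathcal H$. For $p\in\mathcal P_n$ we have $F=\Pi F$ on $\Gamma$. Hence Lemma \ref{lem:gram}, \eqref{inverse} and \eqref{toep} give
\[
\langle F,\Psi\rangle_W=\langle F,\mathbf 1_{k\ge0}e_k+\Pi\mathbf A(n)b_k\rangle+\bigO(\varepsilon_n\|p\|)=\langle F,e_k\rangle+\bigO(\varepsilon_n\|p\|).
\]
Lemma \ref{lem:gram} also provides the $\bar\partial$-estimate required in Lemma \ref{lem:correct}, and \eqref{Fk} follows.
\end{proof}

\subsection{A uniform formula for the kernel}
If $z$ and $w$ are near the same curve $\Gamma_j$, we take $|s_1-s_2|\le\pi\sigma_j$ and define
\begin{equation}\label{In}
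I_n=\int_{-\infty}^ne^{-\xi Z}\,\tilde a(\zeta_1,\xi)\,d\xi,\qquad Z=\zeta_1+\bar\zeta_2.
\end{equation}
If they are near different curves, we put $I_n=0$.

\begin{proposition}\label{prop:master}
For $M$ and then $J$ large enough, uniformly for $0\le x_1,x_2\le C_0h$,
\begin{equation}\label{master}
2\pi e^{-nZ}\mathbf K(\zeta_1,\zeta_2)=I_n+e^{-nZ}\sum_{l=0}^Nn^{1-l}\mathcal E_l(\zeta_1,\zeta_2)+\bigO(n^{-N}).
\end{equation}
The $\mathcal E_l$ are smooth, with derivatives bounded uniformly in $n$, and depend on $n$ only through $\mu_n$ modulo $\Z^g$. If $\Pi(s_1,s_2)$ denotes the kernel of $\Pi$, then
\begin{equation}\label{E0}
\mathcal E_0(is_1,is_2)=4\pi\Pi(s_1,s_2)-\frac{2i}{s_1-s_2},
\end{equation}
where the last term is omitted for different curves.
\end{proposition}
\begin{proof}
Insert \eqref{Fk} into \eqref{Ksum}. There are $\bigO(n)$ terms, and $e^{(k-n)x_2}=\bigO(n)$ on $\Lambda^*$. So the errors in \eqref{Fk} contribute $\bigO(\varepsilon_n)$ to \eqref{master}.

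In $\sum_k\tilde b_k(\zeta_1)\overline{e_k(\zeta_2)}$, we replace the factor $e^{kx_2}$ by $\mathsf e(kx_2)$. Since $e^{-nx_2}|e^{kx_2}-\mathsf e(kx_2)|\le Cn|kx_2|^{J+1}$, this costs $\bigO(\varepsilon_n)$ by \eqref{bk}. We then expand $b_k$ by \eqref{bk} and extend the sums to $\Lambda$. The result has the form of the sum in \eqref{master}. Its contribution to $\mathcal E_0(is_1,is_2)$ is $4\pi(\Pi-\Pi_+)(s_1,s_2)$.

The remaining sum occurs only when both points are near the same $\Gamma_j$. With $y=s_1-s_2$, its contribution to \eqref{master} is
\[
\frac{e^{-iny}}{\sigma_j}\sum_{k\in\Lambda_j,\,k\ge0}f(k)e^{iky},\qquad f(k)=e^{(k-n)(x_1+x_2)}\tilde a(\zeta_1,n-k).
\]
We have added the terms with $k>n+\xi_0$. By the Gaussian decay in Lemma \ref{lem:symbol}, they sum to $\bigO(n^{-N})$ once $M$ is large, independently of $J$.

Let $k_0$ be the least nonnegative element of $\Lambda_j$. The function
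\[
d(y)=\frac{e^{ik_0y}}{\sigma_j(1-e^{iy/\sigma_j})}-\frac iy
\]
is analytic for $|y|<2\pi\sigma_j$. We use the Euler--Maclaurin formula in the form
\begin{equation}\label{EM}
\frac1{\sigma_j}\sum_{k\in\Lambda_j,\,k\ge0}f(k)e^{iky}-\int_0^\infty f(k)e^{iky}dk=\sum_{l<L}\frac{f^{(l)}(0)}{l!}(-i\partial_y)^ld(y)+\bigO\big(\|f^{(L)}\|_{L^1(\R_+)}\big).
\end{equation}
To verify it, replace $y$ by $y+i\epsilon$. For $f=k^l$ the left side equals $(-i\partial_y)^ld$. For $f=(k-k')_+^{L-1}$ it is bounded uniformly in $k'\ge0$ and small $\epsilon$, by the same identity for a shifted lattice. Now apply Taylor's formula with integral remainder, and let $\epsilon\downarrow0$.

The integral in \eqref{EM} equals $e^{iny}I_n$. Each derivative of $f$ gains a factor $\bigO(h)$, so the error is $\bigO(n^2h^L)$. By Lemma \ref{lem:symbol}, $e^{n(x_1+x_2)}f^{(l)}(0)$ is a polynomial in $x_1,x_2$ whose coefficients have expansions in $n,1,n^{-1},\dots$. So the boundary terms also have the form of the sum in \eqref{master}. For $x_1=x_2=0$, only $f(0)=2n+\bigO(1)$ contributes at order $n$. It adds $2d(y)=4\pi\Pi_+(s_1,s_2)-2i/y$ to $\mathcal E_0$, which proves \eqref{E0}.
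\end{proof}

By construction, increasing $J$ beyond $l$ changes $\mathcal E_l$ only by higher powers of $x_1,x_2$. The coefficients obtained below are therefore independent of $J$ once $J$ is large. All constants depend on the wall only through finitely many derivatives of the data, the width $x_0$, and lower bounds for $\rho$ and $\Delta Q$. In particular, they are uniform over compact smooth families of walls.

\section{Proofs of Theorems \ref{thm:macro} and \ref{thm:decay}}\label{sec:macro}

If $z,w$ are near the same curve, repeated integration by parts in \eqref{In} gives
\begin{equation}\label{parts}
I_n=-e^{-nZ}\sum_{l<L}\frac{\partial_\xi^l\tilde a(\zeta_1,n)}{Z^{l+1}}+\bigO\big(n^2(h/|Z|)^L\big).
\end{equation}
In Theorem \ref{thm:decay} we have $|e^{-nZ}|\le e^{-c\sqrt n}$, and $h/|Z|=\bigO(n^{-\epsilon})$ for points near the same curve. The theorem follows from \eqref{Ktrans}, \eqref{master} and \eqref{parts}.

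In Theorem \ref{thm:macro} we have $x_1,x_2=\bigO(1/n)$. Also $\tilde a(\zeta_1,n)=2n+\bigO(1)$, and its $\xi$-derivatives are $\bigO(1)$. For points near the same curve, \eqref{parts} therefore gives $e^{nZ}I_n=2in/(s_1-s_2)+\bigO(1)$. In both cases, \eqref{master} and \eqref{E0} yield
\[
\mathbf K(\zeta_1,\zeta_2)=2n\Pi(s_1,s_2)+\bigO(1).
\]
On $\Gamma$ we have $|F|^2ds=\pi^{-1}|p|^2e^{-nQ-q}\rho^{-1}|dz|$. So $\Pi$ is the transform of $\pi S_n$ in both variables, just as $\mathbf K$ is the transform of $k_n$. Finally,
\[
pe^{-(nQ+q)/2}=\sqrt\pi\,\partial\zeta\,e^{(\fq-q)/2}e^{n(\mathcal V-Q)/2}F,\qquad\partial_\nu(\mathcal V-Q)=-2\rho(1+i\gamma)\ \text{ on }\Gamma.
\]
Moving from $z_1$ to $z$ multiplies the factor in front of $F$ by $e^{-(1+i\gamma(z_1))t_1}(1+\bigO(1/n))$, and similarly for $w$. This proves Theorem \ref{thm:macro}.

\section{Proofs of Theorems \ref{thm:hard} and \ref{thm:semi}}\label{sec:micro}

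We first compute the leading symbols. Put $y=\eta/\sqrt B$. Then $\alpha_0=1/(2\sqrt BH(y))$ and $\alpha_3=-\frac18\partial_\eta^3\alpha_0$. The operator $D$ maps real functions to imaginary ones, so \eqref{A012} and \eqref{rec} give $\re a_1=R_3\alpha_3/\alpha_0^2$. Using \eqref{taylor} and $H'=2H^2-2yH$, we obtain
\begin{equation}\label{a01}
\begin{aligned}
a_0&=2\sqrt B\,H,\\
\re a_1&=-\frac{2\lambda}{3\rho}H\big(3y+2y^3-2(1+y^2)H\big)=-\frac{2\lambda}{3\rho}\Big(3yH-\big((1+y^2)H\big)'\Big).
\end{aligned}
\end{equation}
As $y\to+\infty$, $H=y+\frac1{2y}-\frac1{2y^3}+\bigO(y^{-5})$. Together with \eqref{A012} and \eqref{rec}, this gives
\begin{equation}\label{alarge}
a_0=2\eta+\frac B\eta-\frac{B^2}{\eta^3}+\bigO(\eta^{-5}),\qquad\re a_1=\frac{B\lambda}{\rho\eta^2}+\bigO(\eta^{-4}),\qquad a_2=\frac{r_2}\eta+\bigO(\eta^{-3}).
\end{equation}
For the last formula we used that $Da_0\in\mathfrak S^{-1}$, and hence $a_1\in\mathfrak S^{-2}$.

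\subsection{Proof of Theorem \ref{thm:hard}}
We write $\fp\int b$ for the constant term in the expansion of $\int_{-\infty}^Yb\,d\eta$ in powers of $Y$ and $\log Y$. The next lemma is a simple case of the singular asymptotics lemma of \cite{BS}.

\begin{lemma}\label{lem:sal}
Let $b$ belong to one of the classes $\mathfrak S^{m}$, and write $b\sim\sum_k\beta_k\eta^k$ at $+\infty$. As $h\to0$, uniformly in $s$ and for bounded $\vartheta\in\C$,
\[
\int_{-\infty}^{1/h}e^{-h\vartheta\eta}b\,d\eta\sim\sum_{l\ge0}\frac{(-h\vartheta)^l}{l!}\Big(\fp\!\int\eta^lb+\beta_{-l-1}\log\frac1h\Big)+\sum_k\beta_kh^{-k-1}\fm_k(\vartheta).
\]
\end{lemma}
\begin{proof}
For $b=\eta^k\mathbf 1_{\eta>1}$ the formula is an identity, obtained by integrating the exponential series. Subtracting finitely many such terms leaves a function which is $\bigO(\eta^{-L-1})$ at $+\infty$ and has Gaussian decay at $-\infty$. For this function, Taylor expansion of the exponential gives the formula with error $\bigO(h^{L-1})$.
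\end{proof}

Let $\vartheta=nZ$. By \eqref{In},
\begin{equation}\label{Inexp}
I_n=\sum_{j,m=0}^J\frac{x_1^m}{m!}\,h^{j-2}\int_{-\infty}^{1/h}e^{-h\vartheta\eta}D^ma_j(s_1,\eta)\,d\eta.
\end{equation}
Apply Lemma \ref{lem:sal} to $D^ma_j\in\mathfrak S^{1-j}$. The first sum in the lemma produces the powers $n^{1-(j+l)/2}$, with a logarithm only when $j+l$ is even. The second sum produces integer powers of $n$, at most $n^{2-j}$.

The quantities $n(\zeta_1-is_0)$ and $n(\zeta_2-is_0)$ have expansions in $1/n$, with leading terms $t_1$ and $t_2$. The prefactor in \eqref{Ktrans} and the functions $\mathcal E_l$ also have Taylor expansions in $1/n$. Substituting all of this into \eqref{Ktrans} and \eqref{master} proves \eqref{full}, with $A_0=\frac12\rho^2\cdot2\fm_1(t_1+\bar t_2)$.

Now let $t_1,t_2\ge0$. By \eqref{zeta}, $s_1-s_0$ and $s_2-s_0$ are $\bigO(n^{-2})$, and
\[
\re\vartheta=T-\frac{\kappa T_2}{2\rho n}+\bigO(n^{-2}),\qquad\im\vartheta=\bigO(n^{-1}).
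\]
Since $H=-\frac12(\log\erfc)'$, we have $\int_{-\infty}^YH\,dy=\frac12Y^2+\frac12\log(2\sqrt\pi Y)+o(1)$. The expansion of $(1+y^2)H$ has no constant term. Hence \eqref{a01} gives
\[
\fp\!\int a_0=\frac B2\log\frac{4\pi}B,\qquad\fp\!\int\eta a_0=2B^{3/2}\mathcal I,\qquad\fp\!\int\re a_1=-\frac{2\lambda\sqrt B}\rho\,\mathcal I.
\]
In \eqref{Inexp}, the terms with $j\ge3$ or $m\ge1$ are $\bigO(1)$, except for $(j,m)=(0,1)$. That term is $\bigO(\log n)$, and its real part is $\bigO(1)$ because $Da_0$ is imaginary. Using Lemma \ref{lem:sal} and \eqref{alarge}, we conclude that $\im I_n=\bigO(n)$ and
\begin{align*}
\re I_n={}&2n^2\fm_1(T)+n\frac{\kappa T_2}\rho\fm_2(T)+nB\Big(\frac12\log\frac{4\pi n}B+\fm_{-1}(T)\Big)\\
&-2\sqrt{nB}\Big(BT+\frac\lambda\rho\Big)\mathcal I+\frac12\Big(r_2-\frac{B\lambda T}\rho-\frac{B^2T^2}2\Big)\log n+\bigO(1).
\end{align*}
By \eqref{E0} and Lemma \ref{lem:theta}, the remaining part of \eqref{master} equals $2ne^{-T}\mathcal F_n/\rho+\bigO(1)$.

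The right side of \eqref{master} thus has positive real part of order $n^2$ and imaginary part $\bigO(n)$. Its modulus equals its real part up to $\bigO(1)$. By \eqref{zeta} and \eqref{taylor}, the prefactor in \eqref{Ktrans} has modulus
\[
\frac{\rho^2}2\Big(1-\frac{\kappa T}{\rho n}-\frac{BT_2}{2n}+\bigO(n^{-2})\Big).
\]
Multiplying out, and using $\rho^2B=2\Delta Q$ and $\rho^2r_2=2\Delta q$, we obtain \eqref{five}.

\subsection{Proof of Theorem \ref{thm:semi}}
Here $\re Z\asymp h$. The sum in \eqref{master} is therefore $\bigO(n^{-\infty})$, and so is the cost of extending the integrals in \eqref{Inexp} to $\R$. The exponent $h\vartheta=Z/h$ has an expansion in $h$ with leading term $(\fs_1+\bar\fs_2)/\sqrt B$. The integrands decay exponentially at $+\infty$ and like a Gaussian at $-\infty$, so we may Taylor expand under the integral sign. With \eqref{Ktrans} and \eqref{a01}, this gives the expansion and the value of $E_0$.

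Let $\fs_1,\fs_2>0$ and $\epsilon=(2n\Delta Q)^{-1/2}$. By \eqref{zeta}, \eqref{taylor} and \eqref{a01}, up to $\bigO(\epsilon^2)$,
\begin{gather*}
\sqrt{\mathcal J(z)\mathcal J(w)}=\rho^2(1-\epsilon\kappa\Sigma_1),\qquad\sqrt{nB}\,\re Z=\Sigma_1-\tfrac12\epsilon\kappa\Sigma_2,\\
\phi(\zeta_1)+\phi(\zeta_2)=\Sigma_2+\epsilon\big(\tfrac23\lambda-\kappa\big)\Sigma_3,\qquad\frac{h\re a_1}{a_0}=-\frac{\epsilon\lambda}3\big(3y+2y^3-2(1+y^2)H\big).
\end{gather*}
The other corrections of relative order $\epsilon$ come from $\im Z$, $\im a_1$ and $x_1Da_0$. They are purely imaginary, so they affect $|K_n|$ only by $\bigO(1)$. Adding the four displayed corrections gives $\re E_1$.

\section{Proof of Corollary \ref{cor:hole}}\label{sec:hole}

We differentiate along the family; for a deformation argument at soft edges, see \cite{BHWY}. Let $\beta$ be the velocity of $\Gamma=\partial G_t$ in the direction $\nu$. Since $Z_n(G_t)$ is the Gram determinant of $1,z,\dots,z^{n-1}$,
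\begin{equation}\label{hadamard}
\frac d{dt}\log Z_n(G_t)=-\frac1\pi\int_\Gamma K_n(z,z)\,\beta\,|dz|.
\end{equation}
By \eqref{five} with $t_1=t_2=0$ and $q=0$, uniformly on $\Gamma$ and in $t$,
\[
K_n(z,z)=\frac{\rho^2}2n^2+\frac{\Delta Q}2\,n\log\frac{2\pi\rho^2n}{\Delta Q}+\rho\mathcal F_n\,n-\lambda\mathcal I\sqrt{2n\Delta Q}+\bigO(1).
\]

A dot denotes $\partial_t$ at a fixed point, and $\rho'$ is the derivative of $\rho$ along the normal motion. The boundary conditions for $V$ and $v$ give $\dot V=2\rho\beta$ and $\dot v=\rho'/\rho-\beta\partial_\nu v$ on $\Gamma$. By Green's formula, $\int_Gf\,d\sigma=\frac1{2\pi}\int_\Gamma f\rho\,|dz|$ for harmonic $f$. Differentiating this with $f=1$ gives $\int_\Gamma(\rho'+\kappa\rho\beta)|dz|=2\int_\Gamma\Delta Q\,\beta\,|dz|$. It follows that
\begin{align*}
\frac d{dt}\int_G(V-Q)\,d\sigma&=\frac1\pi\int_\Gamma\rho^2\beta\,|dz|,\\
\frac d{dt}\int_Gv\,d\sigma&=\frac1\pi\int_\Gamma\Big(\Delta Q(1+\log\rho)-\frac\rho2(\kappa+\partial_\nu v)\Big)\beta\,|dz|,\\
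\frac d{dt}\int_\Gamma\sqrt{\Delta Q}\,|dz|&=\int_\Gamma\lambda\sqrt{\Delta Q}\,\beta\,|dz|,\\
\frac d{dt}\mu_{n,j}&=-\frac n{4\pi}\int_{\Gamma_j}\partial_\nu\dot V\,|dz|+\bigO(1)=-\frac n{2\pi}\int_\Gamma\rho\,\partial_\nu\omega_j\,\beta\,|dz|+\bigO(1).
\end{align*}
In view of \eqref{Fn}, the right side of \eqref{hadamard} equals $\frac d{dt}\big(\Phi_n(G_t)+\log\theta(\mu_n)\big)+\bigO(1)$. The function $\log\theta$ is bounded on $\R^g$, uniformly in $t$. Integrating over $0\le t\le1$ finishes the proof.

\appendix
\section{The Szeg\H{o} kernel and the theta function}\label{app}

We use two classical facts. The first concerns the Garabedian kernel $L_G$, see \cite{Bell}. The function $L_G(z,w)-\frac1{2\pi(z-w)}$ is holomorphic, antisymmetric and smooth on $\overline G\times\overline G$, and
\begin{equation}\label{gara}
\overline{S_G(z,w)}=L_G(z,w)\,\nu(z),\qquad z\in\Gamma,\ w\in\overline G\setminus\{z\}.
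\end{equation}
The second is the formula of Hejhal \cite{He} and Fay \cite[Chapter VI]{Fay}, which expresses $S_G$ as the theta function with zero characteristic divided by the prime form of the double. We only need the following consequence. For $w\in G$, the multivalued quotients
\begin{equation}\label{HF}
\frac{S_G(z,w)}{\theta(\mathbf u(z)+\overline{\mathbf u(w)})},\qquad\frac{L_G(z,w)}{\theta(\mathbf u(z)-\mathbf u(w))}
\end{equation}
are holomorphic for $z\in G$ and smooth up to $\Gamma$, apart from the pole of $L_G$ at $z=w$. These facts pass from bounded to unbounded $G$ by a M\"obius map. Both kernels then vanish at infinity.

Formula \eqref{Stheta} is also essentially contained in \cite[Chapter VI]{Fay}. We derive it in order to fix the signs.

\begin{lemma}\label{lem:theta}
Formula \eqref{Stheta} holds. If $z_0\in\Gamma$ and $\zeta(z_0)=is_0$, then
\[
2\pi\Pi(s,s_0)=\frac i{s-s_0}+\frac{\mathcal F_n(z_0)}{\rho(z_0)}+\bigO(s-s_0),\qquad s\to s_0.
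\]
\end{lemma}
\begin{proof}
Let $\Theta(z,w)$ be the quotient of theta functions in \eqref{Stheta}. When $z$ runs once along $\Gamma_j$, $j\ge1$, the vector $\mathbf u(z)$ increases by the $j$-th column of $\tau$. So $\Theta$ is multiplied by $e^{2\pi i\mu_{n,j}}$, while $e^{\mathcal U/2}$ is multiplied by $e^{-2\pi i\mu_{n,j}}$. By \eqref{HF}, the right side of \eqref{Stheta} belongs to $H_n^2$ as a function of $z$.

On $\Gamma$ we have $\mathbf u+\bar{\mathbf u}\in\Z^g$. Hence, for $z\in\Gamma$,
\[
\overline{\Theta(z,w)}=\Theta^*(z,w):=\frac{\theta(\mathbf u(w)-\mathbf u(z)-\mu_n)\,\theta(0)}{\theta(\mathbf u(w)-\mathbf u(z))\,\theta(\mu_n)}.
\]
Let $p\in H_n^2$ and $f=pe^{-\mathcal U/2}$, so that the squared norm of $p$ is $\int_\Gamma|f|^2|dz|$. The function $fL_G\Theta^*$ is single-valued in $G$. By \eqref{HF} its only pole is at $w$, where $\Theta^*=1$. By \eqref{gara} and the residue theorem,
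\[
\int_\Gamma f\,\overline{S_G\Theta}\,|dz|=\frac1i\int_\Gamma fL_G\Theta^*\,dz=f(w).
\]
This proves \eqref{Stheta}.

Now let $z\in\Gamma$ be at signed arclength distance $\ell$ from $z_0$. By \eqref{transform} and \eqref{Stheta},
\[
\Pi(s,s_0)=\frac{e^{i\varphi(z)-i\varphi(z_0)}}{\sqrt{\rho(z)\rho(z_0)}}\,S_G(z,z_0)\,\Theta(z,z_0),\qquad\varphi=\tfrac12\im(\mathcal U-n\mathcal V-\fq)+\arg\nu.
\]
From \eqref{gara} and the antisymmetry of $L_G$ we get $2\pi S_G(z,z_0)=\frac i\ell+\frac\kappa2+\bigO(\ell)$. The Cauchy--Riemann equations give $\partial_\ell\varphi=\frac12\partial_\nu(v-q)+\kappa$ and $\partial_\ell\mathbf u_j=\frac i2\partial_\nu\omega_j$. Since $\theta$ is even and $\Z^g$-periodic,
\[
\Theta(z,z_0)=1-\frac{i\ell}2\sum_{j=1}^g(\partial_j\log\theta)(\mu_n)\,\partial_\nu\omega_j+\bigO(\ell^2).
\]
Finally, $s-s_0=\ell\sqrt{\rho(z)\rho(z_0)}+\bigO(\ell^3)$. Multiplying these expansions and comparing with \eqref{Fn} gives the claim.
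\end{proof}

\end{document}
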